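\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\zed}{{\mathbb Z}}
\newcommand{\ratls}{{\mathbb Q}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cU}{{\cal U}}
\newcommand{\ca}{c_{\rm area}}
\newcommand{\Na}{N_{\rm area}}
\renewcommand{\bold}[1]{\medskip \noindent {\bf #1 }\nopagebreak}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Branched covers of regular polygons\\ with irrational Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

For $n\ge 5$, let $Q_n$ be the flat sphere obtained from the regular
$n$-gon by folding each side in half. The midpoints of the sides
become points $P_j$, $j\in\zed/n\zed$, of cone angle $\pi$, numbered
in cyclic order. The vertices become one point $Z$ of cone angle
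$(n-2)\pi$. Let $\Sigma$ be the set of these $n+1$ points.

Choose a point $p\in Q_n\setminus\Sigma$ and a subset $S$ of
$\zed/n\zed$ with $k$ elements, $0<k<n$. Let $Q(n,S,p)$ be the double
cover of $Q_n$ branched over $p$, over the $P_j$ with $j\in S$, and,
if $k$ is even, over $Z$. Its orientation double cover $X(n,S,p)$ is a
translation surface, which we scale to have area $1$. Let $\cM(n,S)$
be the closure in the stratum of the union over $p$ of the
$SL(2,\reals)$ orbits of these surfaces. We will see that it is an
affine invariant manifold.

For a surface $X$ of area $1$, let $\Na(X,T)$ be the sum of the areas
of its maximal cylinders of circumference at most $T$. If $\nu$ is the
affine probability measure on an affine invariant manifold $\cM$, the
{\em area Siegel--Veech constant} of $\cM$ is defined by
\begin{displaymath}
\int_\cM \Na(X,T)\,d\nu(X)=\ca(\cM)\,\pi T^2 .
\end{displaymath}

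\begin{theorem}
\label{theorem:constant}
Put $\rho(S)=\bigl|\sum_{j\in S}e^{2\pi i j/n}\bigr|^2$. Then
\begin{displaymath}
\pi^2\ca(\cM(n,S))=\frac{n(5n-8)}{8(n-2)}+\frac{3(n-2k)^2}{8n}
+\frac{3\rho(S)}{n(n-2)} .
\end{displaymath}
In particular, the manifold $\cM(5,\{0,1\})\subset\cH(2,2,1,1)$ has
\begin{displaymath}
\pi^2\ca=\frac{47}{12}+\frac{\sqrt5}{10}.
\end{displaymath}
\end{theorem}

Eskin, Kontsevich and Zorich conjectured that $\pi^2\ca$ is rational
for every regular $SL(2,\reals)$-invariant suborbifold of every stratum
of Abelian differentials \cite[Conjecture 1]{EKZ}. All affine
invariant manifolds are regular \cite{AMY}. Thus
Theorem~\ref{theorem:constant} disproves the conjecture.

The interest of the conjecture lies in the following formula
\cite[Theorems 1 and 2]{EKZ}. Let $\cM$ be an affine invariant
manifold of Abelian or quadratic differentials of genus $g$, with cone
angles $\pi\theta_1,\pi\theta_2,\dots$. Let $\Lambda(\cM)$ be the sum
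of the top $g$ Lyapunov exponents of the Teichm\"uller flow on the
bundle $H^1(X,\reals)$. Then
\begin{equation}
\label{eq:EKZ}
\Lambda(\cM)=\frac1{24}\sum_j\left(\theta_j-\frac4{\theta_j}\right)
+\frac{\pi^2}{3}\,\ca(\cM).
\end{equation}
So the conjecture asserts that $\Lambda(\cM)$ is always rational. This
is true for Teichm\"uller curves, where $\Lambda$ is a ratio of degrees
of line bundles \cite{Kontsevich,BM}. It is true for strata of Abelian
differentials \cite{EO,EKZ}, where $\Lambda$ is also a ratio of
intersection numbers \cite{CMSZ}. It is true in genus $2$ and for
hyperelliptic loci \cite{Bainbridge,EKZ}. Quadratic irrationals do occur
when cylinders are counted {\em without} the area weight
\cite{Bainbridge}, but those constants do not enter (\ref{eq:EKZ}). We
know of no earlier counterexample.

\begin{theorem}
\label{theorem:exponents}
{\rm (a)} The positive Lyapunov exponents of $\cM(5,\{0,1\})$ are
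\begin{displaymath}
1,\qquad \frac{25+\sqrt5}{60},\qquad \frac13,\qquad
\frac{15+\sqrt5}{60},
\end{displaymath}
and their sum is $2+\sqrt5/30$.

{\rm (b)} In every genus $g\ge4$ there is an affine invariant manifold
of translation surfaces for which $\Lambda$ is irrational.

{\rm (c)} Every real abelian number field is equal to
$\ratls(\Lambda(\cM(n,S)))$ for some $n$ and $S$.
\end{theorem}

One of these exponents can be seen in a billiard with barriers. Let
$\phi=(1+\sqrt5)/2$ and $0<\alpha<\phi$. From the strip
$\reals\times[0,\phi]$ remove the rectangle $(1,\sqrt5)\times(1,\phi]$,
the barrier $\{0\}\times[0,\alpha]$, and their translates by multiples
of $(2\phi,0)$. Call the resulting table $B_\alpha$.

\begin{theorem}
\label{theorem:billiard}
For every $\alpha\in(0,\phi)$, for almost every direction, and for every
billiard trajectory $(x(t),y(t))$ in $B_\alpha$ which starts in that
direction and is defined for all $t>0$,
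\begin{displaymath}
\limsup_{t\to\infty}\frac{\log|x(t)|}{\log t}=\frac{25+\sqrt5}{60}.
\end{displaymath}
\end{theorem}

Without the barriers this is a quotient of the periodic wind-tree
model, and the rate is $2/3$ \cite{DHL}. The rates found in \cite{DZ}
for other symmetric obstacles are also rational.

Our method comes from the work of Eskin, Masur and Schmoll on
rectangles with barriers \cite{EMS}. They let the branch points of a
torus cover move freely, so that the space of covers is a finite cover
of a space of marked tori. The Siegel--Veech integral can then be
evaluated in cylinder coordinates, one of which is the height of a
branch point. Eskin, Marklof and Morris \cite{EMaMo} replaced the torus
by a lattice surface, and worked out examples over regular polygons.
The new point here is that the base is a sphere. A closed geodesic then
separates the base, and its lift depends on the side which contains the
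moving branch point. The probability of each side is an area, and areas
on a nonarithmetic lattice surface need not be rational.

The same computation shows that, for loci of covers, this is the only
source of irrationality. The precise definition of these loci is given
in \S\ref{sec:covers}.

\begin{theorem}
\label{theorem:field}
Let $Q$ be a half-translation surface whose Veech group is a lattice,
with trace field $K$. Let $\cM$ be a locus of covers of $Q$, branched
over periodic points and over any number of free points. Then
$\Lambda(\cM)\in K$. If no closed regular geodesic separates $Q$, then
$\Lambda(\cM)\in\ratls$.
\end{theorem}

\bold{Remark:} Our counterexamples are nonarithmetic and have rank one.
We do not decide the conjecture in genus $3$, or for manifolds defined
over $\ratls$. Theorem~\ref{theorem:field} suggests that in general
$\Lambda(\cM)$ lies in the field of definition of $\cM$.

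\section{Proof of Theorem~\ref{theorem:field}}
\label{sec:covers}

Let $Q$ be a half-translation surface of area $1$, and let $\Sigma$ be a
finite nonempty set containing its singularities. Suppose that the
affine maps preserving $\Sigma$ have derivatives forming a lattice in
$PSL(2,\reals)$. This lattice has a free subgroup of finite index, which
lifts to the affine group. So we may fix a group $\Gamma$ of affine
maps preserving $\Sigma$ which the derivative identifies with a torsion
free lattice. The surface ${\mathbb H}/\Gamma$ has area $2\pi|\chi|$,
where $\chi$ is its Euler characteristic.

Let $U$ be the space of $r$-tuples $(p_1,\dots,p_r)$ of distinct points
of $Q\setminus\Sigma$. Consider the pairs consisting of such a tuple and
an isomorphism class of connected degree $d$ covers of $Q$, unbranched
outside $\Sigma\cup\{p_1,\dots,p_r\}$. They form a finite covering space
of $U$, on which $\Gamma$ acts by composition with the covering map.
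Let $\cU$ be a connected component. After passing to a subgroup of
finite index, we may assume that $\Gamma$ preserves $\cU$. Lebesgue
measure on $U$ lifts to a $\Gamma$-invariant measure $\mu$ on $\cU$,
which we normalize to have mass $1$.

For $u\in\cU$ let $X_u$ be the covering surface, with the pulled back
flat structure scaled to area $1$. All the $X_u$ lie in one stratum,
and $X_{\gamma u}\cong D\gamma\cdot X_u$ for $\gamma\in\Gamma$. Hence
$(g,u)\mapsto gX_u$ is defined on
\begin{displaymath}
(PSL(2,\reals)\times\cU)/\Gamma,\qquad
(g,u)\sim(g\,D\gamma^{-1},\gamma u).
\end{displaymath}
Let $\nu$ be the image under this map of the probability measure given
by Haar measure and $\mu$. If the quadratic differentials are squares,
we take both square roots with equal weight. They are exchanged by
$-I\in SL(2,\reals)$.

\begin{lemma}
\label{lemma:ergodic}
The measure $\nu$ is $SL(2,\reals)$-invariant and ergodic.
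\end{lemma}

\bold{Proof.} Invariance is clear. For ergodicity it suffices to show
that a pseudo-Anosov element $\gamma\in\Gamma$ is ergodic on $\cU$. We
use Hopf's argument. Near any point, $\cU$ is the product of a cube in
the $r$ stable directions of $\gamma$ and a cube in the $r$ unstable
directions. A stable cube shrinks under forward iteration. So the
forward Birkhoff averages of a continuous function of compact support
are constant on it. Likewise the backward averages are constant on
unstable cubes. The two averages agree almost everywhere, so by
Fubini's theorem they are locally constant almost everywhere. Since
$\cU$ is connected, they are constant almost everywhere.
\qed\medskip

By the theorem of Eskin and Mirzakhani \cite{EMi}, every ergodic
$SL(2,\reals)$-invariant probability measure is the affine measure on an
affine invariant manifold. So the support $\cM$ of $\nu$ is such a
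manifold, and (\ref{eq:EKZ}) applies to it. We call $\cM$ a {\em locus
of covers of $Q$}.

A {\em cylinder of $Q$} will mean a maximal cylinder in
$Q\setminus\Sigma$. Let $C$ be one, with circumference $w_C$, height
$h_C$ and holonomy vector $\pm v_C$. By Veech's theorem \cite{Veech},
the direction of $C$ is a cusp of $\Gamma$, and $Q$ decomposes into
cylinders in that direction. Thus there are finitely many
$\Gamma$-orbits of cylinders, and the stabilizer of $C$ is generated by
a shear, of size $b_C>0$ say. The number
\begin{displaymath}
t_C=b_Ch_C/w_C
\end{displaymath}
is rational, because a power of this shear acts on $C$ as a power of
the Dehn twist.

Let $\ell$ be a closed leaf of $C$ which misses the $p_i$. If the
components of its preimage in $X_u$ cover it with degrees
$e_1,e_2,\dots$, put
\begin{displaymath}
f(\ell,u)=\sum_j\frac1{e_j}.
\end{displaymath}
Let $F(C)$ be the mean of $f(\ell,u)$, where $u$ has law $\mu$ and the
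height of $\ell$ in $C$ is uniformly distributed. The next formula
combines the cusp count for lattice surfaces \cite{Veech,GJ} with the
integration over branch points of \cite{EMS,EMaMo}.

\begin{proposition}
\label{prop:formula}
We have
\begin{displaymath}
\pi^2\ca(\cM)=\frac1{2|\chi|}\sum_C t_C\,F(C),
\end{displaymath}
where $C$ runs over representatives of the $\Gamma$-orbits of cylinders
of $Q$.
\end{proposition}

\bold{Proof.} Let $m_e(C)$ be the mean number of components of degree
$e$ in the preimage of a leaf of $C$. Then $F(C)=\sum_e m_e(C)/e$. Since
$\Gamma$ preserves $\mu$, the number $m_e(C)$ depends only on the orbit
of $C$.

Apart from a set of leaves of area zero, the closed geodesics of $X_u$
are the components of the preimages of leaves of cylinders of $Q$.
Recall that $X_u$ is scaled by $d^{-1/2}$. A component of degree $e$
over $C$ has length $e|gv_C|/\sqrt d$ on $gX_u$, and these components
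sweep out a mean area of $e\,m_e(C)w_Ch_C/d$. Hence
\begin{equation}
\label{eq:mean}
\int_\cU \Na(gX_u,T)\,d\mu(u)=\sum_{{\rm all}\ C}\ \sum_{e=1}^d
\frac{e\,m_e(C)w_Ch_C}{d}\;{\bf 1}\bigl(|gv_C|\le \sqrt d\,T/e\bigr).
\end{equation}

We now average over $g\in PSL(2,\reals)/\Gamma$, one orbit of cylinders
at a time. Rotate so that $C$ is horizontal, and put
$z=g^{-1}\cdot i\in{\mathbb H}$. Then
$|gv_C|^2=w_C^2/\operatorname{Im}z$, and the stabilizer of $C$ is
generated by $z\mapsto z+b_C$. Modulo this translation, the region
$\operatorname{Im}z\ge w_C^2/R^2$ has hyperbolic area $b_CR^2/w_C^2$.
So the mean number of cylinders in the orbit of $C$ with circumference
at most $R$ is
\begin{displaymath}
\frac{b_CR^2}{2\pi|\chi|\,w_C^2}.
\end{displaymath}
Taking $R=\sqrt d\,T/e$, we see that this orbit contributes
\begin{displaymath}
\sum_e\frac{e\,m_e(C)w_Ch_C}{d}\cdot
\frac{b_C\,d\,T^2}{2\pi|\chi|\,e^2w_C^2}
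=\frac{t_C\,F(C)\,T^2}{2\pi|\chi|}
\end{displaymath}
to the mean of (\ref{eq:mean}). Sum over the orbits and divide by
$\pi T^2$.
\qed\medskip

\bold{Proof of Theorem~\ref{theorem:field}.} By (\ref{eq:EKZ}) and
Proposition~\ref{prop:formula} it is enough to consider $F(C)$. Average
$f(\ell,u)$ over the finite fiber of $\cU$ above $(p_1,\dots,p_r)$. The
result is a rational number. It does not change as $\ell$ and the $p_i$
move, provided that no $p_i$ meets $\ell$.

If $\ell$ does not separate $Q$, the space of tuples missing $\ell$ is
connected. The average is then constant, and $F(C)$ is rational.

If $\ell$ separates, choose one of its sides. The average depends only
on the set $J$ of indices for which $p_i$ lies on that side; call it
$f_J$. As $\ell$ moves across $C$, the area $s$ of the chosen side runs
linearly over an interval $[s_C,s_C+a_C]$, where $a_C$ is the area of
$C$. Therefore
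\begin{equation}
\label{eq:F}
F(C)=\frac1{a_C}\int_{s_C}^{s_C+a_C}\sum_J f_J\,s^{|J|}(1-s)^{r-|J|}\,ds .
\end{equation}
The number $s_C$ is a sum of areas of cylinders parallel to $C$. So it
remains to see that areas of cylinders lie in $K$.

This is standard (cf.\ \cite{KS,McMullen}). Let $(Y,\omega)$ be the
orientation cover of $Q$, or $Q$ itself if it is a translation surface.
Lift a pseudo-Anosov element of $\Gamma$ to $Y$, and let $A$ be its
action on cohomology relative to the preimage of $\Sigma$. The stretch
factor and its inverse are, up to sign, simple eigenvalues of $A$. So
the plane spanned by $\operatorname{Re}\omega$ and
$\operatorname{Im}\omega$ is an eigenspace of $A+A^{-1}$, with eigenvalue
in $K$. It is therefore defined over $K$. After a linear change of
coordinates all relative periods lie in $K^2$, so ratios of areas lie
in $K$.
\qed

\section{Cylinder decompositions}
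\label{sec:cylinders}

In this section we find the data of Proposition~\ref{prop:formula} for
$Q=Q_n$. The decompositions are those of Veech \cite{Veech}. We derive
them because we need to know which poles lie on which side of each
cylinder.

\subsection{The cylinders $C_{ij}$.}
Inscribe the $n$-gon in the unit circle, so that the $j$-th side has
midpoint $P_j=\cos(\pi/n)\,e^{2\pi\sqrt{-1}\,j/n}$. For $i\ne j$, the
direction of the chord $P_iP_j$ makes the angle $\pi/2+\pi(i+j)/n$ with
the real axis. It depends only on the class $m$ of $i+j$ in
$\zed/n\zed$, and we call it the {\em direction $m$}.

\begin{lemma}
\label{lemma:cylinders}
In the direction $m$, the surface $Q_n$ decomposes into cylinders
$C_{ij}$, one for each unordered pair with $i\ne j$ and $i+j=m$. Each
leaf of $C_{ij}$ bounds a disc which meets $\Sigma$ in $\{P_i,P_j\}$.
The area of this disc runs linearly from $0$ to the area of $C_{ij}$.
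The ratio of circumference to height of $C_{ij}$ is $4\cot(\pi/n)$, and
its share of the area of $Q_n$ is
\begin{equation}
\label{eq:area}
a_{ij}=\frac4n\sin^2\frac{\pi(i-j)}n
=\frac2n\left(1-\cos\frac{2\pi(i-j)}n\right).
\end{equation}
\end{lemma}

\bold{Proof.} The convex hull of the sides $i$ and $j$ is an isosceles
trapezoid with midline $P_iP_j$. (It is a triangle if the sides are
adjacent.) The trapezoids with $i+j=m$ tile the polygon. The folding
joins the chord at distance $y$ on one side of the midline to the chord
at distance $y$ on the other side. Together they form a closed leaf of
length $2|P_iP_j|$. The region between them becomes a disc of area
$2y|P_iP_j|$ containing $P_i$ and $P_j$. These leaves form $C_{ij}$.

Put $\sigma=|\sin(\pi(i-j)/n)|$. Then $|P_iP_j|=2\sigma\cos(\pi/n)$. A
side of the polygon has length $2\sin(\pi/n)$ and is tangent to the
circle through the midpoints. So the sides $i$ and $j$ meet the chord
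$P_iP_j$ at an angle whose sine is $\sigma$, and the trapezoid has
height $2\sigma\sin(\pi/n)$. Thus $C_{ij}$ has circumference
$4\sigma\cos(\pi/n)$, height $\sigma\sin(\pi/n)$, and area
$2\sigma^2\sin(2\pi/n)$. The polygon has area $\frac n2\sin(2\pi/n)$,
which gives (\ref{eq:area}).
\qed

\subsection{The group $\Gamma_n$.}
By Lemma~\ref{lemma:cylinders}, performing one Dehn twist in every
cylinder of the direction $m$ defines an affine map $\tau_m$ of $Q_n$.
It fixes each point of $\Sigma$, and its derivative is a shear of size
$4\cot(\pi/n)$. Let $\Gamma_n$ be the group generated by the $\tau_m$.

\begin{lemma}
\label{lemma:group}
The derivative identifies $\Gamma_n$ with a torsion free lattice having
$|\chi|=n-2$. Every cylinder of $Q_n$ is the image under $\Gamma_n$ of
exactly one $C_{ij}$, and $t_{C_{ij}}=1$.
\end{lemma}

\bold{Proof.} An affine map with derivative $\pm I$ which fixes a point
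of cone angle $\pi$ is the identity. So the derivative is injective on
$\Gamma_n$.

The $n$ directions are the vertices of an ideal polygon in
${\mathbb H}$. Rotate so that the direction $m$ is horizontal. Then the
vertices are $\infty$ and the points $\cot(\pi l/n)$, $0<l<n$. The two
sides at $\infty$ are the lines $\operatorname{Re}z=\pm\cot(\pi/n)$. The
product of the reflections in them is the translation by
$\pm4\cot(\pi/n)$, which is $D\tau_m^{\pm1}$. Hence $\Gamma_n$ is the
orientation preserving subgroup of the group generated by reflections
in the sides of the polygon.

It follows that ${\mathbb H}/\Gamma_n$ is the double of the polygon, a
sphere with $n$ cusps. The cusps are represented by the $n$ directions,
and the stabilizer of the direction $m$ is generated by $\tau_m$. This
map preserves each cylinder in that direction and twists it once.
\qed

\section{The constants}

\subsection{The constant $\ca$.}
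\label{sec:carea}
Let $Y_n$ be the orientation double cover of $Q_n$. It is branched over
all the $P_j$, and over $Z$ if $n$ is odd. The surface $X(n,S,p)$ is the
normalized fiber product of $Y_n$ and $Q(n,S,p)$ over $Q_n$. These two
double covers are different, since only one is branched over $p$. So
$X(n,S,p)$ is a connected Galois cover of $Q_n$ with group
$(\zed/2\zed)^2$. Adding the two branch sets modulo $2$, we see that the
third intermediate double cover is $Q(n,S^c,p)$, where $S^c$ is the
complement of $S$.

A double cover of the sphere is determined by its branch set, and
$\Gamma_n$ fixes $\Sigma$ pointwise. So each of the families $Q(n,S,p)$
and $X(n,S,p)$ is a $\Gamma_n$-invariant component
$\cU\cong Q_n\setminus\Sigma$ as in \S\ref{sec:covers}. In particular
$\cM(n,S)$ is an affine invariant manifold. We write ${\cal Q}(n,S)$ for
the locus defined by the $Q(n,S,p)$.

\bold{Proof of Theorem~\ref{theorem:constant}.} Put $\epsilon_j=-1$ for
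$j\in S$ and $\epsilon_j=1$ otherwise. We first compute $F(C_{ij})$ for
${\cal Q}(n,S)$. Let $\ell$ be a leaf of $C_{ij}$, and let $D$ be the
disc of Lemma~\ref{lemma:cylinders}. If $D$ contains an even number of
branch points, $\ell$ has two lifts of degree $1$, and $f=2$. Otherwise
it has one lift of degree $2$, and $f=1/2$. Thus
\begin{displaymath}
f=\frac54+\frac34\,\epsilon_i\epsilon_j\ \text{ if }p\notin D,\qquad
f=\frac54-\frac34\,\epsilon_i\epsilon_j\ \text{ if }p\in D .
\end{displaymath}
The probability that $p\in D$ is the normalized area $s$ of $D$, which
is uniformly distributed in $[0,a_{ij}]$. The mean of $1-2s$ is
$1-a_{ij}$. Hence
\begin{equation}
\label{eq:Fij}
F(C_{ij})=\frac54+\frac34\,\epsilon_i\epsilon_j\,(1-a_{ij}).
\end{equation}

We have $\sum_j\epsilon_j=n-2k$. Since the $n$-th roots of unity add up
to zero, we also have
$|\sum_j\epsilon_je^{2\pi\sqrt{-1}\,j/n}|^2=4\rho(S)$. Expanding the
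squares gives
\begin{displaymath}
\sum_{i<j}\epsilon_i\epsilon_j=\frac{(n-2k)^2-n}2,\qquad
\sum_{i<j}\epsilon_i\epsilon_j\cos\frac{2\pi(i-j)}n=\frac{4\rho(S)-n}2 .
\end{displaymath}
By (\ref{eq:area}),
\begin{displaymath}
\sum_{i<j}\epsilon_i\epsilon_j(1-a_{ij})
=\frac{(n-2)(n-2k)^2}{2n}-\frac n2+\frac{4\rho(S)}n .
\end{displaymath}
Summing (\ref{eq:Fij}), and using Proposition~\ref{prop:formula} and
Lemma~\ref{lemma:group}, we obtain
\begin{equation}
\label{eq:cQ}
\pi^2\ca({\cal Q}(n,S))=\frac1{2(n-2)}\left(\frac{n(5n-8)}8
+\frac{3(n-2)(n-2k)^2}{8n}+\frac{3\rho(S)}n\right).
\end{equation}

The disc $D$ contains exactly two branch points of $Y_n$, so $Y_n$ is
trivial over $\ell$. Each lift of $\ell$ to $Q(n,S,p)$ therefore has two
lifts to $X(n,S,p)$, of the same degree. This doubles $f$, and so
$\ca(\cM(n,S))$ is twice $\ca({\cal Q}(n,S))$. This proves the formula.

For $n=5$, the surface $Y_5\in\cH(2)$ is the double pentagon. The cover
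$X(5,S,p)\to Y_5$ is branched exactly over the two preimages of $p$, so
$X(5,S,p)\in\cH(2,2,1,1)$. Finally
$\rho(\{0,1\})=2+2\cos(2\pi/5)=(3+\sqrt5)/2$, and
\begin{displaymath}
\frac{85}{24}+\frac3{40}+\frac{3+\sqrt5}{10}
=\frac{47}{12}+\frac{\sqrt5}{10}.
\end{displaymath}
\qed

\subsection{The constant $\Lambda$.}

\begin{proposition}
\label{prop:Lambda}
Let $\eta=1$ if $k$ is odd and $\eta=0$ if $k$ is even. Then
\begin{displaymath}
\Lambda({\cal Q}(n,S))=\frac{k^2}{4n}-\frac{\eta}{4(n-2)}
+\frac{\rho(S)}{2n(n-2)} .
\end{displaymath}
\end{proposition}

\bold{Proof.} The surface $Q(n,S,p)$ has $2(n-k)$ points of angle $\pi$,
and one point of angle $4\pi$ over $p$. Over $Z$ it has two points of
angle $(n-2)\pi$ if $k$ is odd, and one point of angle $2(n-2)\pi$ if
$k$ is even. So the first term of (\ref{eq:EKZ}) is
\begin{displaymath}
\frac1{24}\left(6k-4n-1-\frac{2+6\eta}{n-2}\right).
\end{displaymath}
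By (\ref{eq:cQ}), the second term is
\begin{displaymath}
\frac1{48}\left(5n+2+\frac4{n-2}\right)
+\frac n{16}-\frac k4+\frac{k^2}{4n}+\frac{\rho(S)}{2n(n-2)} .
\end{displaymath}
Adding the two gives the result.
\qed\medskip

\bold{Remark:} For $k=1$ the cover is a sphere, and the proposition
gives $0$, as it must. As a second check, take the cover of $Q_5$
branched over four of the poles, with no free point. The same
computation gives $\sum F(C_{ij})=14$ and $\Lambda=-1/9+7/9=2/3$, which
is the wind-tree exponent of \cite{DHL}.

\bold{Proof of Theorem~\ref{theorem:exponents}(a).} Let $S=\{0,1\}$.
Decomposing under the deck group gives a splitting of flat bundles
\begin{displaymath}
H^1(X(5,S,p))=H^1(Y_5)\oplus H^1(Q(5,S,p))\oplus H^1(Q(5,S^c,p)).
\end{displaymath}
For $Y_5$ we have $F(C_{ij})=2$ for all ten pairs, so
$\pi^2\ca=10/3$. By (\ref{eq:EKZ}) we get $\Lambda=2/9+10/9=4/3$, and the
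positive exponents on $H^1(Y_5)$ are $1$ and $1/3$.

The other two surfaces are each branched over four points, so they are
tori. Each contributes a single nonnegative exponent. Since
$\rho(S)=\rho(S^c)=(3+\sqrt5)/2$, Proposition~\ref{prop:Lambda} gives
$(15+\sqrt5)/60$ for $k=2$ and $(25+\sqrt5)/60$ for $k=3$.
\qed

\bold{Proof of Theorem~\ref{theorem:exponents}(b).} Let $r=g-3$. Take
the double cover of $Q_5$ branched over $P_0$, $P_1$, the free points
$p_1,\dots,p_r$, and, if $r$ is odd, $Z$. Its orientation cover is a
double cover of $Y_5$ branched over $2r$ points, so it has genus $g$. As
in \S\ref{sec:carea}, these surfaces define a locus of covers of $Q_5$.

Each $p_l$ which lies in the disc $D$ changes the parity of the number
of branch points in $D$. So for this locus
\begin{displaymath}
F(C_{ij})=\frac52+\frac32\,\epsilon_i\epsilon_j\cdot
\frac1{a_{ij}}\int_0^{a_{ij}}(1-2s)^r\,ds
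=\frac52+\frac32\,\epsilon_i\epsilon_j\,G(1-2a_{ij}),
\end{displaymath}
where $G(x)=(1+x+\dots+x^r)/(r+1)$ and the $\epsilon_j$ are those of
$S=\{0,1\}$.

Put $\beta=1/\sqrt5$. By (\ref{eq:area}), $1-2a_{ij}$ equals $\beta$ for
the five adjacent pairs and $-\beta$ for the five other pairs. The sum
of $\epsilon_i\epsilon_j$ is $1$ over the former and $-3$ over the
latter. Now $G(\beta)-3G(-\beta)$ is a rational number plus
\begin{displaymath}
\frac4{r+1}\sum_{l\le r,\ l\ {\rm odd}}\beta^l ,
\end{displaymath}
which is a positive rational multiple of $\sqrt5$. By
Proposition~\ref{prop:formula} and (\ref{eq:EKZ}), $\Lambda$ is
irrational.
\qed

\bold{Proof of Theorem~\ref{theorem:exponents}(c).} By
Theorem~\ref{theorem:constant} and (\ref{eq:EKZ}), the number
$\Lambda(\cM(n,S))$ generates the same field as $\rho(S)$.

Let $K$ be a real abelian field, and let $x$ be an algebraic integer
which generates it. After adding a large rational integer, we may assume
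that all conjugates of $x$ are positive. Then the conjugates of $x^2$
are distinct, so $K=\ratls(x^2)$. By the Kronecker--Weber theorem we can
write $x=\xi_1+\dots+\xi_M$, where the $\xi_l$ are $N$-th roots of unity
for some even $N$. They need not be distinct.

Choose distinct primes $q_1,\dots,q_M$ not dividing $N$, and let
$\omega_l$ be a primitive $q_l$-th root of unity. Then
\begin{displaymath}
x=\sum_{l=1}^M\ \sum_{j=1}^{q_l-1}(-\xi_l\,\omega_l^{\,j}).
\end{displaymath}
The terms are $n$-th roots of unity, for $n=Nq_1\cdots q_M\ge6$. They
are distinct, because their components of order prime to $N$ are
distinct. They therefore define a subset $S$ of $\zed/n\zed$ with
$\rho(S)=x^2$. This subset is nonempty and proper, since $x\neq0$.
\qed

\section{Proof of Theorem~\ref{theorem:billiard}}

We use the following consequence of \cite[Theorem 2]{DHL} and the
genericity theorems of \cite{CE}. It is the criterion by which the
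diffusion rates in \cite{DHL,DZ} are computed. Let $X$ be a translation
surface. Suppose that, over a finite cover of its orbit closure, $H^1$
has a flat symplectic subbundle of rank $2$ with exponents $\pm\lambda$,
where $\lambda>0$. Let $\kappa\ne0$ be an integral class on $X$ lying in
this subbundle. Then, in almost every direction, every infinite forward
orbit satisfies
\begin{equation}
\label{eq:deviation}
\limsup_{t\to\infty}\frac{\log|\langle\kappa,\gamma_t\rangle|}{\log t}
=\lambda .
\end{equation}
Here $\gamma_t$ is the orbit segment of length $t$, closed up by a path
of bounded length.

Let $L$ be the L-shaped polygon with vertices
\begin{displaymath}
A_1=(1,\phi),\quad A_2=(0,\phi),\quad A_3=(0,0),\quad A_4=(\phi,0),\quad
A_5=(\phi,1),\quad (1,1).
\end{displaymath}
Let $Q'$ be its double, a flat sphere with poles at the $A_l$. The
orientation cover of $Q'$ is the golden L surface, which is affinely
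equivalent to the double pentagon \cite{McMullen}. The equivalence
commutes with the hyperelliptic involutions, so it identifies $Q'$ with
$Q_5$.

\begin{lemma}
\label{lemma:labels}
The poles of $Q_5$ can be numbered cyclically so that
$\{A_1,A_3\}=\{P_0,P_1\}$.
\end{lemma}

\bold{Proof.} The side $A_3A_4$ bounds a horizontal cylinder of $Q'$,
and the side $A_2A_3$ bounds a vertical one. Each of these has the share
$\phi/\sqrt5=(5+\sqrt5)/10$ of the area. The group $\Gamma_5$ fixes the
poles. So by Lemma~\ref{lemma:group} and (\ref{eq:area}), neither
$\{A_3,A_4\}$ nor $\{A_2,A_3\}$ is an adjacent pair of poles of $Q_5$.
Hence the two neighbors of $A_3$ are $A_1$ and $A_5$.
\qed\medskip

The quotient of $B_\alpha$ by the translation $(2\phi,0)$ is an annulus.
Let $E$ be its double, a torus. The double of $B_\alpha$ is an
unbranched $\zed$-cover of $E$, given by a nonzero class
$\kappa\in H^1(E,\zed)$. A billiard trajectory lifts to a geodesic on
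$E$, and
\begin{displaymath}
|x(t)|=2\phi\,|\langle\kappa,\gamma_t\rangle|+O(1).
\end{displaymath}

Compose the reflection $x\mapsto-x$ with the exchange of the two copies
of the annulus. This is an involution of $E$ with quotient $Q'$. Its
fixed points are the boundary points of the annulus which are fixed by
the reflection. The two sides of the barrier are exchanged, so these
points are $A_2$, $A_4$, $A_5$ and the tip $p=(0,\alpha)$. By
Lemma~\ref{lemma:labels}, $E$ is affinely equivalent to
$Q(5,\{2,3,4\},p)$. Its orientation cover $X$, scaled to area $1$,
therefore lies in $\cM=\cM(5,\{0,1\})$.

We claim that the orbit of $X$ is dense in $\cM$, for every $\alpha$.
Its closure is an affine invariant manifold \cite{EMM}. In the area $1$
locus such manifolds have odd real dimension, at least $3$, and $\cM$
has dimension at most $5$. If the closure has the same dimension as
$\cM$, it has positive measure, and it equals $\cM$ by
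Lemma~\ref{lemma:ergodic}.

Otherwise the closure has dimension $3$, so the orbit is closed and $X$
is a lattice surface. The affine maps of $X$ with derivative $\pm I$
form a finite normal subgroup, which contains the deck group of
$X\to Q'$. So a subgroup of finite index in the affine group commutes
with the deck group and fixes every zero. It descends to $Q'$ and fixes
$p$. Thus $p$ lifts to a periodic point of the double pentagon. By
M\"oller's theorem \cite{Moller}, the periodic points of this surface
are its Weierstrass points. These lie over the vertices of $L$, and $p$
is not a vertex. This proves the claim.

The pullback of $\kappa$ to $X$ is a nonzero integral class in the
summand $H^1(Q(5,\{2,3,4\},p))$. By Proposition~\ref{prop:Lambda}, the
exponents of this summand are $\pm(25+\sqrt5)/60$. The theorem now
follows from (\ref{eq:deviation}).
\qed

\end{document}
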